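# Two-stage invasion and selection of hexagons in a two-dimensional Swift–Hohenberg equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar step of hexagons invades the unstable homogeneous state of the quadratic–cubic Swift–Hohenberg equation through two fronts with different speeds. A pulled front creates rolls. It travels at exactly the linear spreading speed, with Bramson's logarithmic delay. A slower front converts the rolls into hexagons, and the hexagons inherit the Dee–Langer wave number. The result holds close to onset in a channel with no-flux walls, for an open set of steep initial data and for all large times. It includes a parameter interval in which the intermediate rolls are unstable. The proof combines Liouville theorems for the amplitude system with a stability theorem for wakes that allows non-localised perturbations of the wave number.

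**MSC:** 35B36, 35B40, 35C07, 35K58, 35Q56.
**Keywords:** pattern formation, Swift–Hohenberg equation, front selection, hexagons, two-stage invasion.

## 1 Introduction

A pattern that nucleates in an unstable medium spreads behind a front. For hexagons, formal and numerical studies [PN94, CM99] predict that this can happen in two stages. Stripes parallel to the front appear first, and a slower front then breaks them into hexagonal cells.

Hilder and Jansen [HJ26] constructed slow pattern interfaces for planar Swift–Hohenberg equations. Each of their interfaces has a single speed, which can be prescribed. They leave open which speed and which pattern the initial value problem chooses. In particular, they point to cascades with two speeds and an unstable connecting state. We prove that such a cascade forms in

$$\partial_tu=-(1+\Delta)^2u+\varepsilon^2\mu u+\varepsilon u^2-u^3,\qquad (x,y)\in\mathbb R\times(0,2\pi/\sqrt3),\tag{1.1}$$

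with $\partial_yu=\partial_y^3u=0$ on the walls and $0<\varepsilon\ll1$. By reflection, these are the planar solutions that are even in $y$ and have the transverse period of hexagons.

### 1.1 Amplitude system and nonlinear waves

Replace $u$ by $\varepsilon u$ and put $X=\varepsilon x$, $T=\varepsilon^2t$. Then (1.1) becomes

$$u_T=-\Lambda^2u+f(u),\qquad \Lambda=\varepsilon^{-1}(1+\partial_x^2+\partial_y^2),\qquad f(u)=\mu u+u^2-u^3.\tag{1.2}$$

We use both $x$ and $X$, so that $\partial_x=\varepsilon\partial_X$. For $Z=(A,B)\in\mathbb C^2$, let

$$\Psi(Z)=2\operatorname{Re}(Ae^{ix})+4\operatorname{Re}(Be^{ix/2})\cos(\sqrt3y/2).$$

The ansatz $u=\Psi(Z(X,T))$ leads to

$$\begin{aligned}A_T&=4A_{XX}+\mu A+2B^2-3(|A|^2+4|B|^2)A,\\ B_T&=B_{XX}+\mu B+2A\bar B-3(2|A|^2+3|B|^2)B.\end{aligned}\tag{1.3}$$

This system commutes with $\mathsf R_\theta(A,B)=(e^{2i\theta}A,e^{i\theta}B)$, which shifts the pattern. Rolls and hexagons are the equilibria

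$$Z_R=(A_R,0),\quad A_R=\sqrt{\mu/3},\qquad Z_H=(a,a),\quad 15a^2-2a=\mu,\quad a>0.$$

On a background of rolls with amplitude $\rho$, the mode $B$ grows at the rate

$$g(\rho)=\mu+2\rho-6\rho^2\le\mu+\tfrac16 .$$

Thus $Z_R$ is unstable for $\mu<4/3$. Hexagons have lower energy than rolls for $\mu<\mu_{\max}=(14+6\sqrt6)/15\approx1.913$. We assume $1<\mu<\mu_{\max}$ throughout. Then $1/6<a<A_R$ and $a<2/3$.

**Definition 1.1.** A *steep front* is a real solution $Z_*(X-c_2T)$ of (1.3) that connects $Z_H$ at $-\infty$ to $Z_R$ at $+\infty$ and satisfies

$$A_*'>0>B_*',\qquad c_2>0,\qquad c_2^2>4g(A_R),\qquad B_*(z)=O(e^{-\lambda_+z})\ \text{ for some }\lambda_+>c_2/2 .$$

If rolls are stable, this is a bistable front. If they are unstable, it is a pushed front. Lemma 4.1 shows that a steep front exists for all $\mu\in(\mu_p,\mu_{\max})$, with some $\mu_p<4/3$, and that $c_2\le2\sqrt{\mu+1/6}$.

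### 1.2 Selected speeds and marginal stability

Let $\eta>0$ solve $\mu=4\eta^2+24\varepsilon^2\eta^4$, and set

$$k=\sqrt{1+3\varepsilon^2\eta^2},\qquad c_1=8\eta(1+4\varepsilon^2\eta^2),\qquad \omega=\frac{8\eta k^3}{\varepsilon},\qquad k_{\rm lin}=\frac{\varepsilon\omega}{c_1}.$$

The speed $c_1=4\sqrt\mu+O(\varepsilon^2)$ is the linear spreading speed of (1.2). The number $k_{\rm lin}=1+\varepsilon^2\mu/8+O(\varepsilon^4)$ is the wave number predicted by Dee and Langer [DL83]. Define

$$s_1(T)=c_1T-\frac3{2\eta}\log(1+T).$$

A *critical front* is a decreasing solution of $4Q''+4\sqrt\mu\,Q'+\mu Q-3Q^3=0$ from $A_R$ to $0$. It satisfies $Q(z)=(\alpha z+O(1))e^{-\sqrt\mu z/2}$ as $z\to\infty$, and the coefficient $\alpha>0$ determines the translate.

### 1.3 General strategy and main challenges

The Ginzburg–Landau approximation is valid for bounded $T$, and the solution has no fixed profile in any moving frame. We therefore argue by continuation in time. Near each front, a limit $\varepsilon\to0$, $T\to\infty$ produces an ancient solution of (1.3), which we identify by a Liouville theorem.

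Compactness alone fails in two places, where neutral modes could accumulate errors of order $\varepsilon$. The first is the leading edge of the pulled front. There we use the exact dispersion relation. The second is the wake of each front, where the local wave number could drift. There we use the exact gradient structure and translation invariance of (1.2). The instability of the rolls is controlled by an exponential weight attached to the second front.

### 1.4 Main result of the paper

Write $u_0$ for the mean of $u$ in $y$.

**Theorem 1.2.** *Let $\mu\in(1,\mu_{\max})$ admit a steep front; for example, let $\mu\in(\mu_p,\mu_{\max})$. Let $Z^0$ be continuous with non-negative components, equal to $Z_H$ for $X\ll0$ and to $0$ for $X\gg0$. There is a critical front $Q$ with the following property.*

*For every $\delta>0$ there are $\varepsilon_0,\delta_*,T_0>0$ such that, if $0<\varepsilon<\varepsilon_0$ and the initial value is continuous with*

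$$\sup_{X,y}\,(1+e^{3\sqrt\mu X})\,|u(0)-\Psi(Z^0)|<\delta_*,$$

*then the solution of (1.2) is global and the following statements hold.*

*(a) There is a Lipschitz function $s_2$ on $[T_0,\infty)$ with $|s_2'-c_2|\le\delta$ and $|s_2(T)/T-c_2|\le\delta$ such that the profile*

$$Z^\sharp(X,T)=Z_*(X-s_2(T))+\big(Q(X-s_1(T))-A_R,\,0\big)$$

*describes the solution everywhere. That is, for all $T\ge T_0$ and $X_0\in\mathbb R$ there is $\theta$ with*

$$|u-\Psi(\mathsf R_\theta Z^\sharp)|\le\delta\qquad\text{for }|X-X_0|\le1/\delta .$$

*(b) For large $T$, the function $u_0-i\partial_xu_0$ has no zero in $X\le s_1(T)$. Its continuous argument $\Theta$ satisfies*

$$\Theta(X,T)-\Theta(0,T)=k_{\rm lin}\,x+O(T^{3/4})\qquad\text{as }T\to\infty,$$

*uniformly for $0\le X\le s_1(T)$. The implicit constant depends on the solution.*

So the solution consists of hexagons for $X<s_2$, rolls for $s_2<X<s_1$, and the trivial state for $X>s_1$. The band of rolls need not be present initially, and its width grows linearly. Part (b) is exact at fixed $\varepsilon$: the rolls and the newly formed hexagons both have mean longitudinal wave number $k_{\rm lin}$.

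### 1.5 Related results

Hexagon interfaces with one speed were constructed in [DSSS03, HJ26]. For the one-dimensional Swift–Hohenberg equation, [CE02] bounds the invasion speed from above, and [ES02] proves stability of fronts that are faster than the linear speed. Selection theorems without a comparison principle are available for rigid pulled fronts [AS22] and for pushed pattern-forming fronts in the FitzHugh–Nagumo system [ACR26]; see the survey [AHS25].

Two-stage invasions have been analysed in reaction–diffusion systems with a triangular or competitive structure [HS14, GL19]. Linear stability of a superposition of fronts with an unstable connecting state is studied in [GH25]. We know of no earlier proof of a roll–hexagon cascade in a pattern-forming equation.

Several ideas are borrowed. The comparison of a leading edge with a Dirichlet problem comes from [HNRR13, AS22]. The barriers are those of [FM77, Ro81], and the sliding method is that of [BN91]. Localised energy fluxes are used in the spirit of [GS01]. The auxiliary solution in Section 6 is a nudging construction, as in [AOT14].

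### 1.6 Outline of the paper

Section 2 collects estimates that are uniform in $\varepsilon$. Sections 3 and 4 treat the first and the second front. Section 5 proves the stability of wakes, and Section 6 proves Theorem 1.2. Section 7 discusses what remains open.

## 2 Linear estimates and the amplitude limit

Expand $w=\sum_jw_j(x)e^{ij\sqrt3y/2}$ with real $w_{-j}=w_j$, and write $\langle w\rangle=w_0$. The symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the inner product $\int\langle vw\rangle\,dX$. Constants $C$ and rates $\gamma>0$ may change from line to line and do not depend on $\varepsilon$.

We give $\mathbb C^2$ the inner product $Z\cdot Z'=2\operatorname{Re}(A\bar A')+4\operatorname{Re}(B\bar B')$, which is the cell average of $\Psi(Z)\Psi(Z')$. Let $W'=-f$ and $W(0)=0$. Then (1.3) reads $Z_T=DZ_{XX}-\nabla\mathcal W(Z)$, where $D=\operatorname{diag}(4,1)$ and $\mathcal W$ is the cell average of $W(\Psi(Z))$:

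$$\mathcal W=-\mu(|A|^2+2|B|^2)-4\operatorname{Re}(\bar AB^2)+\tfrac32|A|^4+12|A|^2|B|^2+9|B|^4 .$$

Local distance modulo shifts of the pattern is measured by

$$d(Z,Z';X)=\min_\theta\max_{|X'-X|\le1}|Z(X')-\mathsf R_\theta Z'(X')| .$$

We define amplitudes by the local formula

$$\mathsf Zw=\tfrac12\big(e^{-ix}(w_0-i\partial_xw_0),\ e^{-ix/2}(w_1-2i\partial_xw_1)\big).$$

If $w^s$ denotes the modes $|j|\ge2$, then

$$w=\Psi(\mathsf Zw)+w^s,\qquad \partial_X\mathsf Zw=-i\big(\tfrac12e^{-ix}(\Lambda w)_0,\ e^{-ix/2}(\Lambda w)_1\big).\tag{2.1}$$

Moreover, $\|w^s\|+\|\partial_xw^s\|\le C\varepsilon\|\Lambda w\|$ and $\|w_x\|\le C(\|w\|+\varepsilon\|\Lambda w\|)$.

Suppose that $b=\mathsf b+O(\varepsilon)$, where $\mathsf b$ is a trigonometric polynomial in $x/2$ and $\sqrt3y/2$ whose coefficients are bounded and Lipschitz in $X$. Integration by parts in the oscillating terms gives

$$(bw,w)=\int\operatorname{avg}\big[\mathsf b\,\Psi(\mathsf Zw)^2\big]\,dX+O(\varepsilon)\big(\|w\|^2+\|\Lambda w\|^2\big),\tag{2.2}$$

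where avg is the cell average with frozen coefficients. Likewise, $4\|w_x\|^2=\int D\mathsf Zw\cdot\mathsf Zw\,dX$ up to an error of the same size.

**Lemma 2.1.** *(a) If a solution of (1.2) is bounded by $M$ on $[T-1,T]$, then all derivatives $\partial_T^l\partial_{x,y}^\beta\Lambda^ju$ with $j\le2$ are bounded at time $T$, uniformly in $\varepsilon$.*

*(b) Let $v_T=-\Lambda^2v+bv+h$ on $[T-1,T]$, with $b$ bounded. For every $\kappa>0$,*

$$(|v|+|v_x|+|\Lambda v|)(X,y,T)\le C\|e^{-\kappa|X-\cdot|}v(T-1)\|+C\sup e^{-\kappa|X-\cdot|}|h| .$$

*Proof.* Split the symbol of $e^{-T\Lambda^2}$ by smooth cut-offs around the six critical wave vectors, as in [SU17, Ch. 10]. Near these vectors, the symbol obeys Gaussian bounds in the slow frequency. The rest is a fourth-order parabolic multiplier with an additional factor $e^{-\gamma T/\varepsilon^2}$. The same holds after a bounded imaginary shift of the slow frequency. Hence the kernel $G_T$ satisfies, for $0<T\le1$,

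$$\|e^{\kappa|X|}\Lambda^j\partial^\beta_{x,y}G_T\|_{L^1}\le CT^{-j/2}(1+\varepsilon^2/T)^{|\beta|/4},\qquad\|e^{\kappa|X|}G_T\|_{L^2}\le CT^{-1/4}.$$

Duhamel's formula gives (b). Part (a) follows from the usual regularity iteration for analytic semigroups. ∎

**Lemma 2.2.** *Let $\varepsilon_n\to0$ and let $u_n$ be uniformly bounded solutions of (1.2). We allow a forcing term that tends to zero and has bounded derivatives. After arbitrary translations in $T$, and translations in $x$ by multiples of $4\pi$, a subsequence converges to a bounded solution $Z$ of (1.3) in the following sense. Locally uniformly, away from the initial time,*

$$\mathsf Zu_n\to Z,\quad u_n-\Psi(Z)\to0,\quad\partial_Tu_n-\Psi(Z_T)\to0,\quad\Lambda u_n-\Psi(2iA_X,iB_X)\to0,$$

*and the last three limits also hold for derivatives in $x$ and $y$.*

*If $u_n(0)-\Psi(Z^0)\to0$ locally uniformly, with $Z^0$ continuous, then $Z(0)=Z^0$, and $u_n-\Psi(Z)\to0$ holds up to $T=0$.*

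*Proof.* Let $w$ be $u_n$, $\partial_Tu_n$ or $\Lambda u_n$. By Lemma 2.1 and (2.1), $w=\Psi(\mathsf Zw)+O(\varepsilon_n)$, and $\mathsf Zw$ is uniformly Lipschitz. The Arzelà–Ascoli theorem gives limits. They are identified by testing against $\Psi(Y)$ with $Y\in C_c^\infty$, since $\Lambda\Psi(Y)=\Psi(2i\partial_XY_1,i\partial_XY_2)+O(\varepsilon)$. For the last claim, use $u_n(T)=G_T*u_n(0)+O(T)$ and the convergence of the critical parts of $G_T$ to heat kernels. ∎

Applying this lemma to all translates and continuing in time gives the usual approximation theorem. If $\varepsilon_n\to0$ and $\delta_*\to0$ in Theorem 1.2, then $u_n-\Psi(Z)\to0$ uniformly on every bounded time interval, where $Z$ is the solution with initial value $Z^0$. The kernel bounds propagate the decay $e^{-3\sqrt\mu X}$ on bounded time intervals. So the convergence also holds with the weight $1+e^{2\sqrt\mu X}$.

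**Lemma 2.3.** *Let $u$ be a bounded solution, let $A$ be the first component of $\mathsf Zu$, and let $z=X-s(T)$ with $s$ Lipschitz. The following estimates hold whenever the norms are finite and Lemma 2.1(a) applies.*

*(a) With $w=e^{\kappa z}(u-u_0)$ and $Y=e^{\kappa z}\mathsf Z(u-u_0)$,*

$$\tfrac12\tfrac d{dT}\|w\|^2+\tfrac12\|\Lambda w\|^2\le\int\big(\kappa^2-\kappa s'+g(|A|)\big)|Y|^2dX+C\varepsilon\|w\|^2 .$$

*(b) Let $\chi(X,T)$ be smooth with bounded derivatives. Let $\tilde u$ be bounded, independent of $y$, with amplitude $\tilde A$, and suppose that*

$$\tilde u_T=-\Lambda^2\tilde u+f(\tilde u)+2\mu\chi(u_0-\tilde u).$$

*With $w=e^{\kappa z}(u_0-\tilde u)$ and $Y=e^{\kappa z}\mathsf Z(u_0-\tilde u)$,*

$$\begin{aligned}\tfrac12\tfrac d{dT}\|w\|^2+\tfrac12\|\Lambda w\|^2\le{}&\int\big(4\kappa^2-\kappa s'+\mu-\tfrac32|A|^2-\tfrac32|\tilde A|^2-2\mu\chi\big)|Y|^2dX\\&+C\varepsilon\|w\|^2+C\|w\|\,\|e^{\kappa z}(u-u_0)^2\| .\end{aligned}$$

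*In both cases, $\int|Y|^2dX=\|w\|^2+O(\varepsilon)(\|w\|^2+\|\Lambda w\|^2)$.*

*Proof.* Use (2.2) and the identity

$$(e^{\kappa X}\Lambda^2e^{-\kappa X}w,w)=\|(\Lambda+\varepsilon\kappa^2)w\|^2-4\kappa^2\|w_x\|^2 .$$

In (a), the nonlinearity contributes $(bw,w)$ with $b=f'(u_0)+(1-3u_0)(u-u_0)-(u-u_0)^2$. The middle term averages to zero, the last is non-positive, and the first gives at most $g(|A|)|Y|^2$. In (b), use $\langle f(u)\rangle-f(u_0)=O(\langle(u-u_0)^2\rangle)$ and

$$\operatorname{Re}\big[(|A|^2A-|\tilde A|^2\tilde A)\overline{(A-\tilde A)}\big]\ge\tfrac12(|A|^2+|\tilde A|^2)|A-\tilde A|^2 .\qquad∎$$

Take $\kappa=2\sqrt\mu$ and $s=2.6\sqrt\mu\,T$ in (a). The bracket is then negative, because $\mu>1$. With Lemma 2.1(b), we find that the solutions in Theorem 1.2 satisfy

$$|u-u_0|\le Ce^{-2\sqrt\mu\,(X-2.6\sqrt\mu\,T)}\tag{2.3}$$

as long as they are bounded by a fixed $M$. For the solution of (1.3) with initial value $Z^0$, the maximum principle shows that $A$ and $B$ are non-negative and bounded, and that $B$ satisfies the bound (2.3).

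## 3 The primary front

In this section, $\varepsilon=0$ refers to the solution of (1.3) with initial value $Z^0$. Put

$$\xi=X-c_1T,\qquad\xi_0(T)=-\tfrac3{2\eta}\log(1+T),\qquad z=\xi-\xi_0(T),\qquad\phi=k\xi/\varepsilon+\omega T .$$

### 3.1 A representation of the leading edge

The linear part of the equation for $e^{-i\phi}e^{\eta\xi}u_0$ has the symbol

$$\mathsf a(\varkappa)=-(4+O(\varepsilon))\varkappa^2+O(\varepsilon)\varkappa^3-\varepsilon^2\varkappa^4,\qquad\operatorname{Re}\mathsf a(\varkappa)=-\varkappa^2(2k+\varepsilon\varkappa)^2 .$$

Choose an even cut-off $\chi_0$ with values in $[0,1]$, supported in $[-\frac12,\frac12]$ and equal to one near $0$. Define

$$V=\chi_0(-i\varepsilon\partial_\xi)\big(e^{-i\phi}e^{\eta\xi}u_0\big),\qquad\mathcal N=e^{-i\phi}e^{\eta\xi}\langle u^2-u^3\rangle,\qquad\hat\Gamma(\varkappa,\tau)=\chi_0(\varepsilon\varkappa)e^{\tau\mathsf a(\varkappa)} .$$

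Then

$$V(\xi,T)=\int_{T'\le T}\Gamma(\xi-\xi',T-T')\,d\mathsf m(\xi',T').$$

The measure $\mathsf m$ has density $\mathcal N$ for $T'>0$, and it carries the initial value of $e^{-i\phi}e^{\eta\xi}u_0$ at $T'=0$. For $\varepsilon=0$ the same formula holds with $V=e^{\eta\xi}A$, the kernel $\Gamma$ of $e^{4\tau\partial_\xi^2}$, and $\mathcal N=e^{\eta\xi}(2B^2(1-6A)-3A^3)$.

The even and odd parts of $\hat\Gamma$ in $\varkappa$ satisfy $|\hat\Gamma^e|\le e^{-\tau\varkappa^2}$ and $|\hat\Gamma^o|\le C\tau|\varkappa|^3e^{-\tau\varkappa^2}$. For $z\ge0$, set

$$\mathcal K(z,\zeta,\tau)=\Gamma(z-\zeta,\tau)-\Gamma(-z-\zeta,\tau)=\frac1\pi\int\sin(\varkappa z)\big(\sin(\varkappa\zeta)\hat\Gamma^e+i\cos(\varkappa\zeta)\hat\Gamma^o\big)d\varkappa .$$

It follows that

$$|\mathcal K|\le C(1+|\zeta|)\min\{\tau^{-1/2},\tau^{-1},z\tau^{-3/2}\}.\tag{3.1}$$

The integral of this minimum over $\tau>0$ is $O(\log(2+z))$. The function $\mathcal K_1(z,\tau)=\partial_\zeta\mathcal K(z,0,\tau)$ satisfies $|\mathcal K_1|\le C_0z\tau^{-3/2}$. Moreover, $\tau^{3/2}\mathcal K_1\to z/(16\sqrt\pi)$ as $\varepsilon\to0$ and $\tau\to\infty$.

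**Lemma 3.1.** *Let $T\ge2$. Suppose that $|V(\xi_0(T),T)|\le CT^{-3/4}$ and*

$$\int(1+|\xi|)^3|\mathcal N(\xi,T')|\,d\xi\le C(1+T')^{-5/4}\qquad\text{for }T'\le T.\tag{3.2}$$

*Put $p(T)=\int_{T'\le T/2}\xi'\,d\mathsf m$. Then, with $\xi_0=\xi_0(T)$,*

$$\begin{aligned}V(\xi_0+z,T)-V(\xi_0-z,T)={}&p(T)\mathcal K_1(z,T)+O(zT^{-7/4}\log^3T)\\&+\int_{T/2}^T\!\int\mathcal K(z,\xi'-\xi_0,T-T')\,\mathcal N\,d\xi'dT' .\end{aligned}\tag{3.3}$$

*Proof.* Let $p_0=\mathsf m(\{T'\le T/2\})$. For $T'\le T/2$ we have

$$|\Gamma(\xi_0-\xi',T-T')-\Gamma(0,T)|\le C\big(|\xi_0-\xi'|T^{-1}+T'T^{-3/2}\big).$$

For later times we use $|\Gamma|\le C(T-T')^{-1/2}$. This gives $V(\xi_0,T)=p_0\Gamma(0,T)+O(T^{-3/4})$, and hence $p_0=O(T^{-1/4})$.

Next, for $T'\le T/2$, the Fourier formula for $\mathcal K$ gives

$$\mathcal K(z,\zeta,T-T')=\mathcal K(z,0,T)+\zeta\mathcal K_1(z,T)+O\big(zT^{-5/2}(1+|\zeta|)^3(1+T')\big).$$

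Insert $\zeta=\xi'-\xi_0$ and integrate against $\mathsf m$. The terms containing $p_0$ are $O(zT^{-7/4}\log T)$. By (3.2), the remainder is $O(zT^{-7/4}\log^3T)$. ∎

### 3.2 Convergence to the critical front

**Lemma 3.2.** *Let $A$ be a bounded complex solution of $A_T=4A_{zz}+4\sqrt\mu A_z+\mu A-3|A|^2A$ for $T\le0$. Suppose that*

$$e^{\sqrt\mu z/2}A=\alpha z+O(\log(2+z))\qquad\text{for }z\ge0,$$

*uniformly in $T$, with $\alpha\ge0$. Then $A=0$ if $\alpha=0$. Otherwise, $A$ is the critical front with coefficient $\alpha$.*

*Proof.* Let $Q$ be that front, or zero. The map $A\mapsto|A|^2A$ is monotone, so $w=e^{\sqrt\mu z/2}|A-Q|$ satisfies $w_T\le4w_{zz}$. On $z>-R$, $T>T'$, compare $w$ with

$$Ce^{-\sqrt\mu R/2}+\delta(z+R)+C_{\delta,R}\operatorname{erf}\Big(\frac{z+R}{4\sqrt{T-T'}}\Big).$$

Let $T'\to-\infty$, then $\delta\to0$, then $R\to\infty$. ∎

**Proposition 3.3.** *For $\varepsilon=0$ we have $A\le K_0(1+|z|)e^{-\eta z}$. There is a critical front $Q$ such that $A(s_1(T)+z,T)\to Q(z)$ locally uniformly. For large $T$, the function $A$ has a positive lower bound on $z\le0$ and exceeds $1/6$ on $z\le-C$.*

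*Proof.* Choose $b>1/6$ so close to $1/6$ that

$$\mu A(1-A^2/b^2)\le\mu A-3A^3+2B^2(1-6A)\qquad\text{for }0\le A\le b$$

and all values of $B$ that occur. Then $A$ lies above the solution of the Fisher–KPP equation with this nonlinearity and initial value $b\mathbf 1_{X\le-L}$, for some $L$. By Bramson's theorem [Br83], that solution converges uniformly to a front from $b$ to $0$ in the frame $z=X-s_1(T)$. This proves the lower bounds.

For the upper bound, note three facts. First, $\mathcal K\ge0$ for $\zeta\ge0$. Second, $\mathcal N\le2e^{\eta\xi}B^2\le Ce^{-\gamma T}e^{-\gamma|z|}$ by (2.3). Third, $V+|\mathcal N|\le Ce^{\eta\xi}$.

Write $V(\xi_0+z,T)-V(\xi_0-z,T)=\int\mathcal K\,d\mathsf m$. In the region $\xi'>\xi_0(T)$, discard the negative part of $\mathcal N$. In the region $\xi'<\xi_0(T)$, use the third fact. Then (3.1) gives

$$V(\xi_0+z,T)\le C(1+z)T^{-3/2}\log T\qquad(T\ge2).$$

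This implies (3.2), so $p(T)$ converges to some $p_\infty$. Now apply (3.3), and bound its last term from above by the same sign argument. The result is $V(\xi_0+z,T)\le C(1+z)T^{-3/2}$, which is the claimed bound.

Consequently $|\mathcal N|\le C(1+T)^{-3/2}e^{-\gamma|z|}$, and the last term of (3.3) is $O(T^{-3/2}\log(2+z))$. Every limit as $T\to\infty$ in the frame $z$ therefore satisfies the hypothesis of Lemma 3.2, with $\alpha=p_\infty/(16\sqrt\pi)\ge0$. The lower bound excludes $\alpha=0$. ∎

For $\varepsilon>0$ we propagate the estimate

$$|u_0|\le K(1+|z|)e^{-\eta z}.\tag{3.4}$$

**Proposition 3.4.** *Fix $M$ and a sufficiently large $K$. Let $\varepsilon_n\to0$, and let $u_n$ have initial values as in Theorem 1.2 with $\delta_*\to0$. Suppose that $|u_n|\le M$ and (3.4) hold on $[0,T_n']$, where $T_n'\to\infty$. Then, at time $T_n'$,*

$$u_n-2Q(z)\cos\phi\to0\quad\text{locally uniformly in }z,$$

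*and (3.4) holds at that time with $K/2$ for large $n$.*

*Proof.* By (2.3) and (3.4), $|\mathcal N|\le C_K(1+T)^{-3/2}e^{-\gamma|z|}$. The difference $e^{\eta\xi}u_0-2\operatorname{Re}(e^{i\phi}V)$ contains only frequencies that are damped at the rate $\gamma\varepsilon^{-2}$. It is therefore $O(\varepsilon^2T^{-3/2})$ for $T\ge2$. Also, $|V|\le C_KT^{-3/2}$ for $z\le0$.

We have $\phi=x+O(\varepsilon(|X|+T))$. So, for fixed $T$, Lemma 2.2 and dominated convergence show that $p(T)$ tends to its value at $\varepsilon=0$. The tails of the integral defining $p$ are uniformly small by (3.2). Hence $p(T)\to p_\infty$ whenever $n\to\infty$ and $T\to\infty$ with $T\le T_n'$. For $z\ge0$, formula (3.3) now reads

$$T^{3/2}V(\xi_0+z,T)=p_\infty T^{3/2}\mathcal K_1(z,T)+o(1)z+O\big(C_K\log(2+z)\big).\tag{3.5}$$

On bounded space-time windows, $\phi-x$ is asymptotically constant. Remove this constant phase and pass to the limit with Lemma 2.2. The limit has $B=0$ by (2.3), and Lemma 3.2 identifies it as $Q$.

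Take $K\ge\max\{2M,\,8K_0,\,8C_0p_\infty\}$. For $z\le0$, the bound with $K/2$ follows from $|u_n|\le M$. For $z$ beyond a constant depending on $K$, it follows from (3.5). On the remaining bounded interval, it follows from the convergence to $Q$. ∎

## 4 The secondary front and the amplitude system

For real solutions, put $U=(A_R-A,B)$. System (1.3) becomes $U_T=DU_{XX}+F(U)$. On $\{A\ge1/6,\ B\ge0\}$ it is cooperative, because the off-diagonal entries of $F'$ are $24B(A-\frac16)$ and $12B(A-\frac16)$.

### 4.1 Existence of steep fronts

We use the following theorem [VVV94, Ch. 3]. Suppose that a cooperative system has two ordered, linearly stable equilibria. Suppose that there are finitely many equilibria between them, each with an irreducible Jacobian that has an eigenvalue of positive real part. Then a monotone travelling wave connects the two stable equilibria.

**Lemma 4.1.** *There is $\mu_p\in[1,4/3)$ such that a steep front exists for all $\mu\in(\mu_p,\mu_{\max})$. Every steep front has $c_2\le2\sqrt{\mu+1/6}$.*

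*Proof.* The $A$-nullcline in $A>1/6$ is the graph of a decreasing function $A(B)$, with $A(0)=A_R$. Along it,

$$\Xi(B):=g(A)-9B^2=\frac{(3A-2)(\mu+2A-15A^2)}{2(6A-1)} .$$

Equilibria with $B>0$ are the zeros of $\Xi$. They are stable if $\Xi'<0$ and saddles if $\Xi'>0$. For $\mu>4/3$, the only equilibrium between $Z_R$ and $Z_H$ is the saddle at $A=2/3$, and the cited theorem applies.

For $\mu\le4/3$ close to $4/3$, there is no intermediate equilibrium, and $\Xi$ increases for small $B>0$. Subtract $h(B/\tau)B$ from the right-hand side of the $B$-equation, where $h$ decreases smoothly from $h(0)=1$ to zero on $[1,\infty)$. For small $\tau$, the modified system is bistable with one saddle, so it has a monotone front. Its potential differs from $\mathcal W$ by $O(\tau^2)$.

A front of speed $c$ satisfies

$$(4A'^2+2B'^2-\mathcal W)'=-2c(A'^2+2B'^2),$$

with the modified potential where appropriate. Also,

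$$\mathcal W(Z_R)-\mathcal W(Z_H)=-a^2(15a^2-8a+\tfrac23)>0 .$$

Hence $c>0$, and the same identity bounds $|A'|$ and $|B'|$. By monotonicity, $\int(A'^2+2B'^2)\le C$. Therefore $c\ge c_0>0$, uniformly for small $\tau$ and $\mu$ near $4/3$. Choose $\mu_p$ so that $c_0^2>4g(A_R)$ for $\mu\in(\mu_p,4/3]$.

The function $r=-B'/B>0$ solves $r'=r^2-cr+G$, where $G\le g(A)\le\mu+1/6$ is the growth rate in the $B$-equation. In a bistable system, $G(+\infty)<0$. So $r$ cannot remain below $c$ for all large $z$, since it would then become negative. If $\lambda_+\in(c/2,c)$ and $\lambda_+^2-c\lambda_++G<0$ on $[R,\infty)$, it follows that $r\ge\lambda_+$ on $[R,\infty)$. This gives steepness for $\mu>4/3$, and the same decay for the modified fronts.

If $c^2>4(\mu+1/6)$, then $r$, which starts at $0$, could never reach $c/2$. This proves the bound on the speed, for steep fronts and for the modified fronts.

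Finally, normalise the modified fronts by $B(0)=a/2$ and let $\tau\to0$. A subsequence converges to a monotone front from $Z_H$ to $Z_R$. Since $A$ increases and $g$ decreases on $[1/6,\infty)$, the constants $R$ and $\lambda_+$ can be chosen independently of $\tau$. The limit is thus steep. ∎

### 4.2 Real solutions

Let $U_*$ be the steep front in the variables $U$, and put $\lambda=c_2/2$. Both components of $U_*$ decay exponentially at $+\infty$.

Choose a smooth positive vector function $\Phi$ as follows. For $z\le0$, it is a constant Perron vector of $F'$ at the hexagons. For $z\ge1$, it equals $(1,e^{-\lambda z})$. Since $\lambda^2-c_2\lambda+g(A_R)<0$ and $B_*=o(e^{-\lambda z})$, there are $R,\gamma>0$ with

$$D\Phi''+c_2\Phi'+F'(U_*)\Phi\le-3\gamma\Phi\qquad\text{for }|z|\ge R.\tag{4.1}$$

For any small $\gamma$, a large $L$, all small $\nu>0$ and all $h$, the functions

$$U^\pm=U_*(\zeta_\pm)\pm\nu e^{-\gamma T}\Phi(\zeta_\pm),\qquad\zeta_\pm=X-c_2T-h\mp L\nu(1-e^{-\gamma T}),\tag{4.2}$$

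are super- and subsolutions for $T\ge0$. Indeed, the defect is $\pm\nu e^{-\gamma T}$ times

$$-L\gamma U_*'-\gamma\Phi-\big(D\Phi''+c_2\Phi'+F'(U_*)\Phi\big)+O(\nu)\Phi .$$

This is positive by (4.1) for $|\zeta_\pm|\ge R$, and by $U_*'<0$ for $|\zeta_\pm|\le R$. We replace the second component of $U^-$ by its positive part. This changes the first equation only by $O(\nu^2e^{-2\gamma T})$.

**Lemma 4.2.** *A real solution for $T\le0$ that lies between two translates of $U_*(X-c_2T)$ is itself such a translate.*

*Proof.* Work in the frame $z=X-c_2T$. Let $\tilde U$ be a limit of time translates of the solution $U$ as $T\to-\infty$. Let $h$ be minimal with $\tilde U\le U_*(z-h)$ for all times.

Suppose that the difference has a positive lower bound on $|z|\le R$, with $R$ large. Then $\tilde U\le U_*(z-h')$ on this set for some $h'<h$. On $|z|\ge R$, the difference $\tilde U-U_*(z-h')$ is $O(\Phi)$ and solves a cooperative linear system. By (4.1) and the trapping, $e^{-\gamma T}\Phi$ is a supersolution of that system. Comparison from time $-\infty$ gives $\tilde U\le U_*(z-h')$ everywhere, a contradiction.

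Hence a limit of time translates of $\tilde U$ touches $U_*(z-h)$. By the strong maximum principle, it coincides with this front. So $U(T_j)\to U_*(\cdot-h)$ along a sequence $T_j\to-\infty$. By the trapping, the convergence holds in the supremum norm relative to $\Phi$. The barriers (4.2), started at $T_j$ with $\nu\to0$, give $U=U_*(z-h)$. ∎

Fix the intermediate speed $c_m=3.5\sqrt\mu$, and note that $c_2<2.2\sqrt\mu$. Since $\lambda(c_m-c_2)\le c_m^2/8<1.8\mu$, the right-hand side of (2.3) satisfies

$$e^{-2\sqrt\mu(X-2.6\sqrt\mu T)}\le e^{-\gamma T}e^{-\gamma(X-c_mT)}e^{-\lambda(X-c_2T)}\qquad\text{for }X\ge c_mT.\tag{4.3}$$

**Proposition 4.3.** *The solution of (1.3) with initial value $Z^0$ satisfies $\sup_X|Z-Z^\sharp|\to0$ as $T\to\infty$, for some $s_2(T)=c_2T+O(1)$. Moreover, for $X\le c_mT$ and $z=X-c_2T$,*

$$|A-A_R|\le C(e^{-\gamma z}+e^{-\gamma T}),\qquad B\le C(e^{-\lambda_+z}+e^{-\gamma T}e^{-\lambda z}).\tag{4.4}$$

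*Proof.* In the sector $2.7\sqrt\mu T\le X\le3.9\sqrt\mu T$, for large $T$, we have $A>1/6$ and $B=O(e^{-\gamma T})$. There, $A-A_R$ solves a heat equation with damping $3A(A+A_R)$ and exponentially small forcing. An exponential barrier gives $|A-A_R|\le Ce^{-\gamma T}$ at $X=c_mT$.

Now consider limits of $Z$ around points with $T\to\infty$. Between $c_mT$ and $s_1(T)$, at diverging distance from $s_1(T)$, they are entire solutions of the scalar equation with a positive lower bound. So they equal $A_R$. With Proposition 3.3, this proves the convergence on $X\ge c_mT$.

On $X\le c_mT$, the limits are entire solutions with $A\ge1/6$. Comparison with spatially constant solutions shows that they satisfy $a\le A\le A_R$ and $B\le a$. So these inequalities hold at a large time $T_0$ up to an arbitrarily small error. Also, $Z(X,T_0)\to Z_H$ as $X\to-\infty$.

Hence $U(T_0)$ lies between two barriers (4.2), started at $T_0$, with sufficiently large positive and negative shifts. For small $\gamma$, the ordering persists on the boundary $X=c_mT$, by (4.3) and the first paragraph. Comparison in $X\le c_mT$ gives (4.4). It also shows that every limit in the frame $X-c_2T$ lies between two translates of $U_*$. Lemma 4.2 completes the proof. ∎

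### 4.3 Complex solutions

**Proposition 4.4.** *Given $M,C_*,\kappa>0$, there is $\delta>0$ with the following property. Let $Z$ solve (1.3) for $T\le0$, with $|Z|\le M$. Let $|s'-c_2|\le\delta$ and $z=X-s(T)$. Suppose that, everywhere,*

$$d(Z,Z_*(\cdot-s);X)\le\delta,\qquad|A-A_R|\le C_*e^{-\kappa z},\qquad|B|\le C_*e^{-\lambda z}.$$

*Then $(A,\pm B)$ is a translate of $Z_*(X-c_2T)$.*

*Proof.* **Step 1: $Z$ is real.** The vector $I=(\operatorname{Im}A,\operatorname{Im}B)$ solves $I_T=DI_{XX}+\mathcal MI$, where

$$\mathcal M=\begin{pmatrix}\mu-3|A|^2-12|B|^2&4\operatorname{Re}B\\2\operatorname{Re}B&\mu-6|A|^2-9|B|^2-2\operatorname{Re}A\end{pmatrix}.$$

At $\mathsf R_\theta Z_H$ we have $\mathcal MI\cdot I=-4a(I_1-2I_2\cos\theta)^2\le0$. At $Z_R$ we have $\mathcal M=\operatorname{diag}(0,-\mu-2A_R)\le0$. Fix $0<\kappa'<\min\{\kappa,c_2/8\}$. For large $R$ and small $\delta$,

$$\tfrac d{dT}\|e^{\kappa'z}I\|^2\le-\gamma\|e^{\kappa'z}I\|^2+C\|I\|_{L^2(|z|\le R)}^2 .$$

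So the finite number $N=\sup_T\|e^{\kappa'z}I\|$ is at most $C\sup_T\|I\|_{L^2(|z|\le R)}$.

Suppose that $N>0$ along a sequence of solutions with $\delta\to0$. After translation and a possible change of sign of $B$, these solutions converge to $Z_*$. Here the bound on $A-A_R$ fixes the phase. The functions $I/N$, suitably translated in time, converge to a non-zero ancient solution of

$$I_T=DI_{zz}+c_2I_z+\mathcal M(Z_*)I,\qquad|I_1|+|I_2|\le Ce^{-\kappa'z}.$$

This system is cooperative and has the positive steady solution $I_*=(2A_*,B_*)$. After increasing $R$, the function $e^{-\gamma T-\kappa'z}I_*$ is a supersolution on $z\le-R$, and $e^{-\gamma T-\kappa'z}(1,1)$ is one on $z\ge R$.

Let $\sigma$ be the least number with $|I_j|\le\sigma I_{*,j}$ on $|z|\le R$ for all times and $j=1,2$. Comparison from time $-\infty$ extends this inequality to all $z$. A limit of time translates touches $\pm\sigma I_*$, so it equals $\pm\sigma I_*$ by the strong maximum principle. Decay at $+\infty$ forces $\sigma=0$, a contradiction.

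**Step 2: $Z$ is the front.** Now $A>1/6$, and we may assume $B>0$ for $z\le R$. On $z\ge R$, the function $e^{\lambda z}\max\{-B,0\}$ is a bounded ancient subsolution of a damped equation with zero boundary values. Hence $B\ge0$.

If $\delta$ is small, then at every time $T'$ the solution lies between two barriers (4.2), started at $T'$, whose positions differ from $s(T')$ by at most a constant depending on $C_*$. Apply comparison and let $T'\to-\infty$. This traps $U$ between two translates of the front, and Lemma 4.2 applies. ∎

## 5 Stability of the wakes

Let $Z_\infty$ be $Z_H$ or $Z_R$, and let $\mathcal O=\{\mathsf R_\theta Z_\infty\}$. In the case of rolls, we consider only functions independent of $y$, so that $B=0$.

In both cases, the Hessian of $\mathcal W$ is non-negative on $\mathcal O$, and its kernel is tangent to $\mathcal O$. For hexagons, the quadratic part of $\mathcal W(a+r_1+iq_1,\,a+r_2+iq_2)$ is

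$$(4a-6a^2)(r_1^2+2r_2^2)+(12a^2-2a)(r_1+2r_2)^2+2a(q_1-2q_2)^2 .$$

Write $d(X,T)=d(\mathsf Zu(T),Z_\infty;X)$.

**Proposition 5.1.** *Given $M$ and $0<c_-<c_+$, there is $\delta_1>0$ with the following property. Let $\varepsilon_n\to0$ and $T_n\to\infty$. Let $u=u_n$ solve*

$$u_T=-\Lambda^2u+f(u)+h\qquad\text{on }[T_n-2,T_n^*],$$

*with $|u|\le M$. Suppose that $h$ and each of its derivatives in $T,x,y$ are exponentially small in $T$, uniformly in $n$. Let $s=s_n$ satisfy $c_-\le s'\le c_+$, and define the age of a point by*

$$\tau=\min\{T-T_n,\ s(T)-X\}.$$

*Assume that*

*(i) $d\le\delta_1$ for $X\le s(T)$;*

*(ii) for every fixed $R$, we have $d\to0$ uniformly on $\{X\le s(T)+R,\ \tau\le R\}$.*

*Then $d\to0$ uniformly on $\{\tau\ge0\}$. For large $n$, we also have $|u_T|+|u_{Tx}|\le C(1+\tau)^{-1/4}$ on this set.*

*Proof.* Let $v=u_T$ and $\ell=\sqrt{1+\tau}$, and define

$$m(X,T)=\sup_{|X'-X|\le1,\ y}\big(|v|+|v_x|+|\Lambda v|\big),\qquad\mathcal E(X,T)=\ell\int_{X-\ell}^{X+\ell}m^2\,dX' .$$

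At bounded age, (ii) and Lemmas 2.1 and 2.2 give $\mathcal E\to0$. Consider any sequence of points $(X_0,T_0)$ with $\ell=\ell(X_0,T_0)\to\infty$, such that $\mathcal E\le1$ on $\{\tau\ge0\}$ up to time $T_0$. We show that $\mathcal E(X_0,T_0)\to0$ and $d(X_0,T_0)\to0$. By continuity in time, this proves $\mathcal E\le1$ throughout, and both conclusions follow.

Fix $c>0$ so small that all ages in the window

$$|X-X_0|\le8\ell,\qquad T_0-c\ell^2\le T\le T_0$$

are comparable to $\ell^2$. Put $\mathfrak m(T)^2=\int_{|X-X_0|\le4\ell}m^2dX$. Then $\mathfrak m^2\le C/\ell$ in this window.

**Step 1: energy and dissipation.** Let $e=\langle\frac12(\Lambda u)^2+W(u)\rangle-\mathcal W(Z_\infty)$. For a fixed $N\ge1$, take the weight

$$\rho=\rho_0(X)\,\vartheta(s(T)-X),\qquad\rho_0=\exp\Big(-\sqrt{1+(X-X_0)^2/(N\ell)^2}\Big).$$

Here $\vartheta$ is smooth, vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. Integration by parts gives

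$$\frac d{dT}\int\rho e\,dX+(\rho v,v)=\int\rho_Te\,dX+\big(2\rho_X\partial_x\Lambda u+\varepsilon\rho_{XX}\Lambda u+\rho h,\ v\big).$$

By (ii), the terms containing a derivative of $\vartheta$ are $o(1)\rho_0(s(T))$. Their time integral is $o(1)N\ell$. The initial energy and the contribution of $h$ are also $o(1)N\ell$.

The remaining terms are at most $\frac12(\rho v,v)+C(N\ell)^{-2}\int\rho\,dX$. The definition of the age gives $\int_{T_n}^{T_0}\!\int\rho\le CN\ell(\ell^2+N\ell)$. Therefore

$$\int\rho e\,dX\Big|_{T_0}+\frac12\int_{T_n}^{T_0}(\rho v,v)\,dT\le o(1)N\ell+C\ell/N .\tag{5.1}$$

By Lemma 2.2, local averages of $e$ converge to those of $\frac12DZ_X\cdot Z_X+\mathcal W(Z)-\mathcal W(Z_\infty)$. This density is non-negative by (i), and it vanishes on an interval only if $Z$ is a constant in $\mathcal O$ there. A partition of unity shows that the first term of (5.1) is at least $-o(1)N\ell$. If $d\ge\delta$ throughout $|X-X_0|\le\ell$, that term is at least $c(\delta)\ell-o(1)N\ell$, with $c(\delta)>0$.

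Let $n\to\infty$ and then $N\to\infty$, and use Lemma 2.1(b) for $v$. We obtain

$$\int_{T_0-c\ell^2}^{T_0}\mathfrak m^2\,dT=o(\ell),\qquad d(X_1,T_0)\to0\ \text{ for some }|X_1-X_0|\le\ell .\tag{5.2}$$

**Step 2: a lower bound for the linearisation.** Put $\mathcal H=\Lambda^2-f'(u)$. Then

$$v_T=-\mathcal Hv+h_T,\qquad\mathcal Hu_x=-v_x+h_x .$$

Let $w=\zeta v$, where $\zeta$ is a cut-off on the scale $\ell$, equal to one on $|X-X_0|\le2\ell$ and supported in $|X-X_0|\le3\ell$. We claim that

$$(\mathcal Hw,w)\ge-C\ell^{-2}\mathfrak m^2-C\ell e^{-\gamma T}.\tag{5.3}$$

We first split $w$ into a local translation and a remainder. Let $\mathsf t=\mathsf Zu_x$. By (i), Lemma 2.2 and interpolation, $|\Lambda u_x|+|\mathsf t'|\le\delta'$ in the window, where $\delta'$ is small with $\delta_1$. Moreover, $\mathsf t$ is close to the tangent vector $(iA,iB/2)$ of $\mathcal O$. Decompose pointwise

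$$\mathsf Zw=\psi_0\mathsf t+\mathsf n,\qquad\mathsf n\cdot\mathsf t=0 .$$

Let $\psi$ be the mollification of $\psi_0$ on the scale $\sqrt\varepsilon$ in $X$. Define

$$r=w-\psi u_x,\qquad q=\Lambda w-\psi\Lambda u_x,\qquad E=\|q\|^2+\|\mathsf n\|^2 .$$

By (2.1), $\psi_0'\mathsf t+\mathsf n'=(\mathsf Zw)'-\psi_0\mathsf t'$ is controlled pointwise by $\Lambda w-\psi_0\Lambda u_x$. Use $\mathsf n'\cdot\mathsf t=-\mathsf n\cdot\mathsf t'$ and $\|\psi-\psi_0\|\le C\sqrt\varepsilon\|\psi_0'\|$. This gives

$$\|\psi_0'\|+\|\mathsf n'\|+\|\psi'\|+\sqrt\varepsilon\|\psi''\|\le C\sqrt E .$$

Since $\Lambda r=q-2\psi'u_{xx}-\varepsilon\psi''u_x$, we also have

$$\|\Lambda r\|+\|r\|+\|r_x\|\le C\sqrt E,\qquad\|r-\Psi(\mathsf n)\|\le C\sqrt{\varepsilon E}.$$

The product rule $\Lambda(\psi\varphi)=\psi\Lambda\varphi+2\psi'\varphi_x+\varepsilon\psi''\varphi$ yields the identity

$$\begin{aligned}(\mathcal Hw,w)={}&\big(\mathcal Hu_x,\psi(w+r)\big)+\|q\|^2-(f'(u)r,r)\\&-2\big(\Lambda u_x,\ \varepsilon\psi'^2u_x+2\psi'r_x+\varepsilon\psi''r\big).\end{aligned}\tag{5.4}$$

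Averaging as in (2.2) gives

$$-(f'(u)r,r)=\int\mathcal W''(\mathsf Zu)[\mathsf n,\mathsf n]\,dX+O(\sqrt\varepsilon)E .$$

The Hessian is positive on $\mathsf n$, because $\mathsf n$ is orthogonal to $\mathsf t$. The second line of (5.4) is $O(\delta')E$. Thus, for small $\delta_1$, the last three terms of (5.4) add up to at least $c'E$, with $c'>0$.

In the first term of (5.4), $h_x$ contributes $O(\ell e^{-\gamma T})$. Next,

$$(v_x,\psi w)=-\frac\varepsilon2\int(\psi\zeta)'\langle v^2\rangle\,dX,\qquad|\zeta v|\le C|\psi|+|r| .$$

It follows that

$$|(v_x,\psi(w+r))|\le\tfrac14c'E+C\|\psi m\|^2+C\ell^{-2}\mathfrak m^2 .$$

Finally, $\psi$ has compact support, $\|\psi\|\le C\mathfrak m$ and $\mathfrak m^2\le C/\ell$. Hence

$$\|\psi m\|^2\le2\|\psi\|\,\|\psi'\|\,\mathfrak m^2\le C\ell^{-1}\mathfrak m\sqrt E .$$

Young's inequality gives (5.3).

**Step 3: decay of $u_T$.** The same product rule gives

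$$(\mathcal Hv,\zeta^2v)=(\mathcal Hw,w)-\|2\zeta'v_x+\varepsilon\zeta''v\|^2+2\varepsilon(\Lambda v,\zeta'^2v).$$

With (5.3), we obtain

$$\tfrac d{dT}\|w\|^2\le C\ell^{-2}\mathfrak m^2+C\ell e^{-\gamma T}.$$

By (5.2), $\|w\|^2=o(1/\ell)$ at some time in the first half of the window. By (5.2) again, this remains true up to $T_0$. Lemma 2.1(b) gives $\mathcal E(X_0,T_0)\to0$.

**Step 4: the wave number.** Define the momentum flux

$$J=\Big\langle u_x\partial_x\Lambda u-u_{xx}\Lambda u+\varepsilon\big(\tfrac12(\Lambda u)^2+W(u)\big)\Big\rangle .$$

It satisfies $J_X=-\langle(v-h)u_x\rangle$. In the limits of Lemma 2.2, it converges to $-DZ_X\cdot(iA,iB/2)$. By (5.2), $J(X_1,T_0)\to0$. By Step 3, $\int_{|X-X_0|\le\ell}m\,dX\to0$ at time $T_0$.

Consequently, any limit around $(X_0,T_0)$ satisfies, at that time and on all of $\mathbb R$,

$$DZ''=\nabla\mathcal W(Z),\qquad DZ'\cdot(iA,iB/2)=0,$$

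and it stays within $C\delta_1$ of $\mathcal O$.

Let $\varrho(Z)$ be half the squared distance to $\mathcal O$ in the metric $DY\cdot Y$. Let $Y$ be the corresponding normal displacement. Along the limit solution,

$$\frac{d^2}{dX^2}\varrho(Z)=\varrho''(Z)[Z',Z']+Y\cdot\nabla\mathcal W(Z).$$

The first term is non-negative, because $Z'$ is almost normal to $\mathcal O$ in this metric. The second is at least $c''\varrho$, with $c''>0$. A bounded non-negative function with this property vanishes. So $Z$ takes values in $\mathcal O$, and the zero flux makes it constant. Hence $d(X_0,T_0)\to0$. ∎

## 6 Proof of the main theorem

Take arbitrary sequences $\varepsilon_n\to0$ and $\delta_{*,n}\to0$, with corresponding solutions $u=u_n$. It suffices to show that, for large $n$, the solution is global, (b) holds, and the errors in (a) tend to zero uniformly for $T\ge T_n$. Here $T_n\to\infty$ may be taken arbitrarily slowly.

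### 6.1 The continuation argument

Let $Z$ be the solution in Proposition 4.3. Choose $T_n$ so slowly growing that, on $[0,2T_n]$,

$$(1+e^{2\sqrt\mu X})\,|u-\Psi(Z)|\le e^{-T_n^2}$$

and (3.4) holds with $K/2$.

Let $\chi=\chi(X-c_mT)$ be a smooth increasing cut-off, zero for $X\le c_mT-1$ and one for $X\ge c_mT$. For $T\ge T_n$, define $\tilde u$, independent of $y$, by

$$\tilde u_T=-\Lambda^2\tilde u+f(\tilde u)+2\mu\chi(u_0-\tilde u),\qquad\tilde u(T_n)=(1-\chi)\Psi(Z_R)+\chi u_0(T_n).$$

This solution follows the primary front but has no secondary front.

Fix a large $M$, then $K$ as in Proposition 3.4, and then a small $\delta_0$. Consider the following conditions.

- **(B1)** $|u|\le M$, $|\tilde u|\le M$, and (3.4) holds.
- **(B2)** For some $s\le3\sqrt\mu T$, we have $d(\mathsf Zu,Z_*(\cdot-s);X)\le\delta_0$ for all $X\le c_mT$.
- **(B3)** $d(\mathsf Z\tilde u,(Q(\cdot-s_1),0);X)\le\delta_0$ for all $X$.

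They hold strictly at $T_n$, by Proposition 4.3. Suppose that they hold on $[T_n,T_n^*]$. We show that they improve, uniformly in $T_n^*$.

**Step 1: the position of the second front.** Let $\delta'$ denote quantities that tend to zero as $\delta_0\to0$ and $n\to\infty$. In that limit, (B2) forces the local limit at a given time to be exactly $\mathsf R_\theta Z_*$. By uniqueness for (1.3), it then travels at speed $c_2$.

So the positions in (B2) at times $T$ and $T+\tau$, with $0\le\tau\le1$, differ by $c_2\tau$ up to $\delta'$. Interpolation gives a Lipschitz function $s_2$ with $|s_2'-c_2|\le\delta'$ and $s_2(T_n)=c_2T_n+O(1)$, for which (B2) holds with $\delta'$ in place of $\delta_0$. In particular, the constraint $s\le3\sqrt\mu T$ is never attained.

**Step 2: estimates ahead of the second front.** Put $z=X-s_2(T)$. We claim that, for some fixed $\kappa>0$,

$$|u-u_0|\le Ce^{-\lambda z},\qquad|u_0-\tilde u|\le Ce^{-\kappa z}.\tag{6.1}$$

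The constant $C$ does not depend on $\delta_0$ once $\delta_0$ is small.

For the first bound, apply Lemma 2.3(a) with rate $\lambda$. Fix a large $R$. On $s_2+R\le X\le c_mT$, the bracket is close to $g(A_R)-c_2^2/4<0$. This is where steepness controls the instability of the rolls. The region $z\le R$ contributes a bounded term, and so does the region $X\ge c_mT$, by (2.3) and (4.3). Thus

$$\tfrac d{dT}\|w\|^2\le-\gamma\|w\|^2+C .$$

At time $T_n$, the weighted norm is bounded by (4.3) and (4.4). Lemma 2.1(b) gives the pointwise estimate.

For the second bound, apply Lemma 2.3(b) with a small $\kappa\le c_2/8$. On $s_2+R\le X\le c_mT$, both $|A|$ and $|\tilde A|$ are close to $A_R$, so the bracket is at most $-\kappa c_2/4$. On $X\ge c_mT$, it is at most $4\kappa^2-\mu<0$. The forcing is bounded by the first estimate, and the initial norm by (4.4). We conclude in the same way.

**Step 3: the first front and the rolls.** By Proposition 3.4, estimate (3.4) improves to $K/2$. Moreover, $u-2Q(X-s_1)\cos\phi\to0$ on windows around $s_1(T)$ of a slowly growing radius $2R_n$, uniformly in $T$. By (6.1), the same holds for $\tilde u$.

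The forcing $2\mu\chi(u_0-\tilde u)$ is exponentially small in $T$, by (6.1). Its derivatives are exponentially small by interpolation with Lemma 2.1(a). For bounded $T-T_n$, Lemma 2.2 shows that $\tilde u$ remains $o(1)$-close to $\Psi(Q(X-s_1),0)$.

We can therefore apply Proposition 5.1 to $\tilde u$, with $Z_\infty=Z_R$, $s=s_1-R_n$ and initial time $T_n+3$. Hypothesis (i) follows from (B3). Ahead of the window, we use (3.4) and (6.1). We conclude that the distance in (B3) tends to zero uniformly.

**Step 4: the second front.** For $T\le2T_n$, the distance in (B2) tends to zero by Proposition 4.3. For later times, take a limit around $(s_2(T),T)$. It is an ancient solution of (1.3).

By Step 3, the corresponding limit of $\tilde u$ is a constant $\mathsf R_\theta Z_R$. After removing this phase, (B2) and (6.1) give the hypotheses of Proposition 4.4, provided that $\delta_0$ is small. So the limit is a translate of the steep front, up to $\mathsf R_\theta$.

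After a bounded correction of $s_2$, the distance in (B2) therefore tends to zero on windows of slowly growing radius $2R_n$, uniformly in $T$. Repeating Step 1 gives $s_2'=c_2+o(1)$. Ahead of these windows, (6.1) and Step 3 show that the distance also tends to zero.

**Step 5: the hexagons.** Apply Proposition 5.1 to $u$, with $h=0$, $Z_\infty=Z_H$ and $s=s_2-R_n$. Hypothesis (i) follows from (B2), and hypothesis (ii) from Step 4. Hence the distance in (B2) tends to zero behind the windows as well.

The distances in (B2) and (B3) are now $o(1)$, and (3.4) holds with $K/2$. It follows that $|u|,|\tilde u|\le M/2$, if $M$ was chosen large enough. Thus (B1)–(B3) hold for all $T\ge T_n$ when $n$ is large.

Every local limit of $u$ is, up to one constant rotation $\mathsf R_\theta$, the corresponding limit of $Z^\sharp$. This proves part (a).

### 6.2 The selected wave number

Fix a large $n$; constants may now depend on $n$. We have $u_0-i\partial_xu_0=2Ae^{ix}$, and $|A|$ has a positive lower bound on $X\le s_1(T)$. So $\Theta$ is defined there, and $|\Theta_T|\le C\sup_y(|u_T|+|u_{Tx}|)$.

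By Step 3, $\Theta-\phi$ stays close to one fixed multiple of $2\pi$ along the curve $X=s_1(T)$. Therefore

$$\Theta(s_1(T),T)=\omega T+O(\log T)=k_{\rm lin}\,s_1(T)/\varepsilon+O(\log T).$$

Now fix $X$, and follow it from the time at which the first front reaches it. It spends a bounded time in the windows around the two fronts. In between, Proposition 5.1 bounds $\tilde u_T$ and $\tilde u_{Tx}$ by $C(1+\tau)^{-1/4}$. The corresponding derivatives of $u-\tilde u$ are $O(e^{-\gamma(X-s_2)})$, by (6.1) and interpolation. Behind the second front, Proposition 5.1 applies to $u$ itself.

In each wake, the age $\tau$ grows at least linearly in time. Hence the total change of $\Theta(X,\cdot)$ up to time $T$ is $O(T^{3/4})$. The same bound holds, from time $T_n$ on, for the bounded set of points $0\le X\le s_1(T_n)$. This proves part (b). ∎

## 7 Discussion

**A pulled second front.** The theorem needs a steep front. For smaller $\mu$, the second front is expected to be pulled, and our proof does not cover that case. Its leading edge would lie in slowly modulated rolls. An analogue of Section 3 would then require decay rates for the roll wave number that Proposition 5.1 does not supply.

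**The exact second speed.** The first speed, its logarithmic delay and the mean wave number are exact at fixed $\varepsilon$. The second speed is determined only up to an error that vanishes as $\varepsilon\to0$. We do not prove convergence to an exact modulated roll–hexagon interface.

**Other geometries.** The channel fixes the transverse period and the orientation in which the leading rolls belong to the hexagonal lattice. In other directions, the fastest rolls are not compatible with the lattice, and the simulations in [HJ26] show a disordered wake. Selection in those directions, and for radial invasion, remains open.

## References

[ACR26] M. Avery, P. Carter, B. de Rijk. Selection of pushed pattern-forming fronts in the FitzHugh–Nagumo system. arXiv:2603.24851.

[AHS25] M. Avery, M. Holzer, A. Scheel. Selection mechanisms in front invasion. arXiv:2512.07764.

[AOT14] A. Azouani, E. Olson, E. S. Titi. Continuous data assimilation using general interpolant observables. *J. Nonlinear Sci.* 24 (2014).

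[AS22] M. Avery, A. Scheel. Universal selection of pulled fronts. *Commun. Amer. Math. Soc.* 2 (2022).

[BN91] H. Berestycki, L. Nirenberg. On the method of moving planes and the sliding method. *Bol. Soc. Brasil. Mat.* 22 (1991).

[Br83] M. Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. *Mem. Amer. Math. Soc.* 44 (1983).

[CE02] P. Collet, J.-P. Eckmann. A rigorous upper bound on the propagation speed for the Swift–Hohenberg and related equations. *J. Stat. Phys.* 108 (2002).

[CM99] Z. Csahók, C. Misbah. On the invasion of an unstable structureless state by a stable hexagonal pattern. *Europhys. Lett.* 47 (1999).

[DL83] G. Dee, J. S. Langer. Propagating pattern selection. *Phys. Rev. Lett.* 50 (1983).

[DSSS03] A. Doelman, B. Sandstede, A. Scheel, G. Schneider. Propagation of hexagonal patterns near onset. *European J. Appl. Math.* 14 (2003).

[ES02] J.-P. Eckmann, G. Schneider. Non-linear stability of modulated fronts for the Swift–Hohenberg equation. *Comm. Math. Phys.* 225 (2002).

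[FM77] P. C. Fife, J. B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. *Arch. Ration. Mech. Anal.* 65 (1977).

[GH25] L. Garénaux, B. Hilder. Linear convective stability of a front superposition with unstable connecting state. Preprint (2025).

[GL19] L. Girardin, K.-Y. Lam. Invasion of open space by two competitors: spreading properties of monostable two-species competition-diffusion systems. *Proc. Lond. Math. Soc.* 119 (2019).

[GS01] T. Gallay, S. Slijepčević. Energy flow in formally gradient partial differential equations on unbounded domains. *J. Dynam. Differential Equations* 13 (2001).

[HJ26] B. Hilder, J. Jansen. Slow-moving pattern interfaces in general directions for a two-dimensional Swift–Hohenberg-type equation. arXiv:2604.09530.

[HNRR13] F. Hamel, J. Nolen, J.-M. Roquejoffre, L. Ryzhik. A short proof of the logarithmic Bramson correction in Fisher–KPP equations. *Netw. Heterog. Media* 8 (2013).

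[HS14] M. Holzer, A. Scheel. Accelerated fronts in a two-stage invasion process. *SIAM J. Math. Anal.* 46 (2014).

[PN94] L. M. Pismen, A. A. Nepomnyashchy. Propagation of the hexagonal pattern. *Europhys. Lett.* 27 (1994).

[Ro81] F. Rothe. Convergence to pushed fronts. *Rocky Mountain J. Math.* 11 (1981).

[SU17] G. Schneider, H. Uecker. *Nonlinear PDEs: A Dynamical Systems Approach.* Amer. Math. Soc., 2017.

[VVV94] A. I. Volpert, V. A. Volpert, V. A. Volpert. *Traveling Wave Solutions of Parabolic Systems.* Amer. Math. Soc., 1994.
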